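\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\HH}{\mathbb H}
\newcommand{\ZZ}{\mathbb Z}

\begin{document}

\title[The growth rate of quasi-Fuchsian surface subgroups]{The growth rate of quasi-Fuchsian surface subgroups of closed hyperbolic $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For any closed oriented hyperbolic $3$-manifold $M$, we study the number of quasi-Fuchsian surface subgroups of $\pi_1(M)$ of genus at most $g$. We prove that this number is $(\mathsf c g)^{2g}e^{o(g)}$ for a constant $\mathsf c=\mathsf c(M)>0$, whether the subgroups are counted up to conjugacy or up to commensurability. This confirms the quasi-Fuchsian form of a conjecture of Kahn and Markovic.
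\end{abstract}

\maketitle

\section{Introduction}

The good pants construction of Kahn and Markovic \cite{KM1} produces quasi-Fuchsian surface subgroups in every closed hyperbolic $3$-manifold $M$, and it produces a great many of them. Let $s_1(g)$ and $s_2(g)$ be the numbers of commensurability classes and of conjugacy classes of quasi-Fuchsian closed orientable surface subgroups of $\pi_1(M)$ of genus at most $g$.

In \cite{Mas}, Masters gave an upper bound of the form $g^{cg}$. In \cite{KM2}, Kahn and Markovic found the correct exponent:
$$(c_1g)^{2g}\le s_1(g)\le s_2(g)\le (c_2g)^{2g}$$
for large $g$. They conjectured that $c_1$ and $c_2$ can be taken arbitrarily close to each other \cite[Conjecture 1.1]{KM2}. In \cite{HRW}, Han, Rao and Wan extended these bounds to cusped manifolds, and stated the conjecture for quasi-Fuchsian subgroups. As far as we know, the conjectured limit has not been shown to exist for any $M$.

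In \cite{LM}, Liu and Markovic computed the panted cobordism group of a closed hyperbolic $3$-manifold, and in \cite{Sun}, Sun carried the computation over to cusped manifolds. One idea drives both papers. The connection principle trades arbitrary loops for good curves, which form a finite set, and homology is then the only obstruction to filling these by good pants. This idea has been used to build individual surfaces with prescribed features, recently in \cite{LRS}. We use it here to count surfaces.

\begin{theorem}\label{main}
For any closed oriented hyperbolic $3$-manifold $M$, there is a constant $\mathsf c(M)>0$ such that
$$\lim_{g\to\infty}\frac{s_1(g)^{1/2g}}{g}=\lim_{g\to\infty}\frac{s_2(g)^{1/2g}}{g}=\mathsf c(M).$$
\end{theorem}

This is the case of closed $3$-manifolds of the conjecture as stated in \cite{HRW}. The original wording in \cite{KM2} counts all surface subgroups, so it also counts virtual fibers, which are the only other ones. Our proof uses the domain of discontinuity and does not treat virtual fibers. It also gives no formula for $\mathsf c(M)$.

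\begin{question}
Does Theorem \ref{main} remain true if virtual fibers are counted? Does it hold for cusped manifolds?
\end{question}

The task is to turn many surfaces of one large genus into comparably many of every much larger genus. Finite covers are far too few for this. Instead, we cut the given surfaces open, divide them into cells, and reglue the cells in all ways that preserve the local pattern. Three difficulties arise.

First, the given surfaces are not uniformly quasi-Fuchsian, so a regluing need not be $\pi_1$-injective. We remove a small random part of each surface, after which the rest is uniformly quasiconvex. Second, one subgroup has exponentially many cell structures, which would spoil the constant. We therefore produce the cells by a local rule. Third, the reglued surfaces have boundary. They must be closed up with area linear in the boundary length, with a constant independent of how distorted they are, and in factorially many ways. This is where the idea of \cite{LM,Sun} enters.

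Several other ingredients are borrowed. The count of regluings is the computation behind Bowen's $f$-invariant \cite{Bow}, and sparse cuts of hyperbolic surfaces appear in \cite{LLM}. Our wheels are modelled on the hamster wheels of Kahn and Wright \cite{KW}. Joining good surfaces at an angle along curves with wide collars comes from \cite{KM2}.

The paper is organized as follows. Section \ref{goodpants} recalls the results on good pants that we need, and Section \ref{prelim} collects some geometric and counting lemmas. We cut surfaces open in Section \ref{cutting} and reglue them in Section \ref{regluing}. Section \ref{constructions} constructs the pieces used to close them up, and Section \ref{proof} proves Theorem \ref{main}.

\section{Preliminary on the good pants construction}\label{goodpants}

We write $M=\Gamma\backslash\HH^3$. From now on a \emph{surface subgroup} is a quasi-Fuchsian closed orientable one, and its \emph{size} is $|\chi|$. Let $a(n)$ be the number of conjugacy classes of size $n$, and put
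$$A=\limsup_{n\to\infty}\frac{a(n)^{1/n}}{n}.$$
By \cite{KM2}, we have $A>0$ and $a(n)\le(A_1n)^n$ for some $A_1\ge1$. We will show that $\mathsf c(M)=2A$.

Elements of $\mathrm{PSL}_2(\mathbb C)$ are called \emph{frames}. We give this group a left-invariant metric, and let $o=(0,1)$ in the upper half-space. We put
$$t(z)=z+1,\qquad \iota(z)=e^{-R}/z,\qquad D_\kappa=\{|z|\le\kappa\}.$$

As in \cite{Sun}, an $(R,\epsilon)$-\emph{good curve} is a conjugacy class in $\Gamma$ whose complex length $L$ satisfies $|L-2R|<2\epsilon$. An $(R,\epsilon)$-\emph{good pants} is an oriented pair of pants in $M$ whose complex half lengths are $\epsilon$-close to $R$. There are finitely many of each. If $c\in\Gamma$ is good, choose a coordinate in which $c(z)=e^Lz$, and define the $c$-invariant \emph{sectors}
$$S_c(\theta,w)=\{e^{xL+i\varphi}\mid x\in\mathbb R,\ |\varphi-\theta|<w\}.$$
We call $\theta$ the direction and $w$ the half-width of the sector.

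\begin{theorem}[Connection principle; {\cite[Lemma 4.15]{LM}}, cf.\ {\cite[Theorem 4.1]{Sun}}]\label{connect}
Let $\eta>0$, and let $R$ be sufficiently large. For any frames $h,k$, there are $\gamma\in\Gamma$ and a frame $h'$ such that $d(h,h')<\eta$ and $d(\gamma k,h'\iota)<\eta$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 5.2]{LM}}]\label{cobordism}
For small $\epsilon$ and large $R$, the group of good curves modulo boundaries of good pants is isomorphic to $H_1(\mathrm{SO}(M);\ZZ)$, compatibly with the maps to $H_1(M;\ZZ)$. In particular, a null-homologous rational combination of good curves bounds a rational combination of good pants.
\end{theorem}

\begin{theorem}\label{goodsurface}
Let $w>0$. For small $\epsilon$ and large $R$, there is a connected closed oriented surface $\Sigma$, with a pants decomposition and a $\pi_1$-injective map to $M$, such that the following hold.
\begin{enumerate}
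\item All its pants are good, and every good pants occurs.
\item The group $\pi_1(\Sigma)$ is $(1+w)$-quasiconformally conjugate to a Fuchsian group.
\item Let $G_0<\Gamma$ be a conjugate of $\pi_1(\Sigma)$, and let $c\in G_0$ be a cuff. For some $\theta$, the limit set of $G_0$ minus the fixed points of $c$ consists of an arc in $S_c(\theta,w)$ and an arc in $S_c(\theta+\pi,w)$.
\item Every good $c\in\Gamma$ and every $\theta$ arise as in (3).
\end{enumerate}
\end{theorem}

Parts (1) and (2) are in \cite{KM1} and \cite[Theorems 2.9 and 2.10]{LM}. Part (3) is the distortion estimate by which (2) is proved in \cite[Section 2 and Appendix]{KW}. It says that, seen from any point of a cuff, the limit set is close to the circle spanned by the cuff and the slowly turning normal field through the feet. These fields are the directions of our sectors. Part (4) follows from (1) and (3), since splitting a good curve gives good pants with feet arbitrarily near any normal direction (\cite[Construction 4.17]{LM}, \cite[Lemma 5.2]{Sun}).

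We now fix the following data, in this order.
\begin{itemize}
\item An integer $n_0>16A_1/A^2$. A surface subgroup is \emph{small} if its size is less than $n_0$. The convex hulls of the limit sets of small subgroups form a locally finite $\Gamma$-invariant family. Let $H$ bound the number of them that contain a given point.
\item The integer $J=100(H+1)$, and a sufficiently small $w<1/J$.
\item Numbers $\epsilon$, then $\eta\ll\epsilon$, then $R$, for which the three theorems hold.
\item A $\Gamma$-invariant set $\Phi$ of frames with finitely many orbits, which is $\eta'$-dense for some $\eta'\ll\eta$.
\item A good curve $c_0$ of complex length $L_0$, and an integer $p$ with $|e^{L_0/p}-1|<\eta$.
\end{itemize}
A small parameter $\delta$ will be chosen afterwards. The letter $C$ denotes constants that depend only on $M$ and the above data, and never on $\delta$. We write $\xi(\delta)$ for quantities that depend only on these data and $\delta$, and tend to $0$ with $\delta$.

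\section{Preliminary on hyperbolic geometry and counting}\label{prelim}

Let $G$ be a surface subgroup of size $n$. Choose a component $\Omega$ of its domain of discontinuity and a Riemann map $f:\HH^2\to\Omega$. Then $X=G\backslash\Omega$ is a hyperbolic surface of area $2\pi n$.

For $u\in\mathrm{PSL}_2(\mathbb R)$, let $\mathsf m(u)$ be the M\"obius map with the same $2$-jet at $i$ as $f\circ u$. By Koebe's theorem, all the univalent maps $\mathsf m(u)^{-1}\circ f\circ u$ lie in one compact family, which does not depend on $G$. The formula $E(u(i))=\mathsf m(u)o$ defines the $G$-equivariant Epstein map $E:\HH^2\to\HH^3$.

\begin{lemma}\label{epstein}
The map $E$ is $C$-Lipschitz, the systole of $X$ is at least $1/C$, and the $E$-preimage of a ball of radius $x$ has area at most $Ce^{2x}$.
\end{lemma}

\begin{proof}
Compactness gives the first statement, and the second follows since $M$ is closed. Compactness also shows that the $f$-image of the unit disc about $y\in\HH^2$ has visual area at least $1/C$, as seen from $E(y)$. Since $f$ is injective, the preimage of a unit ball contains at most $C$ points that are $2$-separated. A ball of radius $x$ is covered by $Ce^{2x}$ unit balls.
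\end{proof}

Let $Y\to X$ be a connected graph whose edges have length at most $C$. To each lifted vertex $u(i)$, assign equivariantly a frame in $\Phi$ within distance $C$ of $\mathsf m(u)$. Label each edge by the $\Gamma$-orbit of the pair of frames at its ends. There are at most $C$ labels, and the labelled graph determines the image of $\pi_1(Y)$ in $\Gamma$ up to conjugacy.

A labelled graph with at most $e$ edges, presented as a rooted tree with $j$ further edges, can be chosen in at most
\begin{equation}\label{graphs}
C^e e^{j}
\end{equation}
ways. Indeed, choose the tree, then the multiset of endpoints of the further edges, then a matching of these endpoints, and then the labels.

We also use the tree--cotree decomposition. In a cellulated closed surface of genus $g$, take a spanning tree and a dual spanning tree disjoint from it. Exactly $2g$ edges remain, and together with the tree they carry the fundamental group.

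The \emph{$r$-thin part} of $X$ is the union of the essential loops of length at most $r$.

\begin{lemma}\label{thin}
For any $r,\mu>0$, there is $\kappa>0$ such that the following holds for large $n$. At most $n^{(1-\kappa)n}$ conjugacy classes of size $n$ have an $r$-thin part of area at least $\mu n$.
\end{lemma}

\begin{proof}
In this proof, constants may depend on $r$ and $\mu$.

{\bf Step I.} We find a linear number of loops of bounded length that are independent in $H_1(X;\ZZ/2)$. Take a maximal family of $k$ disjoint simple closed geodesics of length at most $r$. By the systole bound, the thin part lies in a bounded neighborhood of this family, so $k$ is at least a fixed multiple of $n$.

If the family cuts $X$ into at most $9k/10$ pieces, it spans a subspace of dimension at least $k/10$. Otherwise, at least $k/4$ pieces have at most two boundary curves, and hence have positive genus. At least $k/8$ of these have area at most $16\pi n/k$, and so have bounded diameter. Each of them contains a loop of bounded length that is nonzero in its homology modulo boundary curves. These loops are independent.

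{\bf Step II.} Triangulate $X$ with $O(n)$ edges, of bounded length, and with bounded valence. By Step I and bounded valence, there are $b\ge2\kappa n$ disjoint independent simple edge cycles of bounded length, for a fixed $\kappa>0$. Choose a spanning tree that contains all but one edge of each cycle. By independence, the cotree can be chosen to avoid the $b$ omitted edges.

So $G$ is carried by a tree with $n+2$ further edges, of which $b$ join vertices at bounded distance in the tree. These $b$ edges can be chosen in $e^{O(n)}$ ways. By \eqref{graphs}, there are at most $e^{O(n)}n^{n+2-b}$ possibilities for $G$.
\end{proof}

By a diagonal argument, we can fix sets $\mathcal T_n$ of conjugacy classes of size $n$ with the following properties. For large $n$ they omit at most $(An/2)^n$ classes. For each fixed $r$, the $r$-thin part of $X$ has area $o(n)$, uniformly for $G\in\mathcal T_n$.

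\begin{lemma}\label{frobenius}
Let $\gamma\ge2$. For large $D$, every even element of the symmetric group $S_D$ is a product of $\gamma$ commutators in at least $D!^{2\gamma-1}$ ways. For all $D$, a surface group of size $n$ has at most $CD\cdot D!^{n}$ subgroups of index $D$.
\end{lemma}

\begin{proof}
By Frobenius' formula, the number of ways to write $\sigma$ is $D!^{2\gamma-1}\sum_\chi\chi(\sigma)\chi(1)^{1-2\gamma}$. The two linear characters contribute $2$ to the sum. The others contribute at most $\sum_{\chi(1)>1}\chi(1)^{-2}$ in absolute value, which tends to $0$ by \cite[Theorem 1.1]{LS}. For the second statement, take $\sigma=1$ and divide by $(D-1)!$.
\end{proof}

\section{Cutting a surface open}\label{cutting}

\subsection{A uniformly quasiconvex subsurface}

\begin{proposition}\label{cut}
For any small $\delta>0$, there is $K$ such that the following holds for any $r$, all large $n$, and all $G\in\mathcal T_n$. There is a compact, possibly disconnected, hyperbolic surface $F$ with geodesic boundary, whose interior is a subsurface of $X$, such that:
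\begin{enumerate}
\item $\partial F$ has length at most $\delta n$, the number $n_F=|\chi(F)|$ is at least $(1-\delta)n$, and the complement $X_1$ of $F$ is connected;
\item every point of $F$ is within $K$ of $\partial F$;
\item $E$ is a $(K,K)$-quasi-isometric embedding on each lift $\tilde F\subset\HH^2$ of a component of $F$;
\item $F$ contains no closed geodesic shorter than $r$.
\end{enumerate}
\end{proposition}

When two boundary curves of $F$ coincide in $X$, we insert an annulus between them and regard it as part of $X_1$.

\begin{proof}
Fix $\ell$ so large that $\ell^2e^{-\ell/2}\ll\delta$.

{\bf Step I.} We first arrange (2). Let $Z$ be a shortest closed geodesic of $X$; its length is $o(n)$. As long as some point is farther than $\ell$ from $Z$, take a point $x$ at maximal distance $\rho$ from $Z$. The shortest segments from $x$ to $Z$ do not all start into an open half-plane. So two or three of them leave only angles at most $\pi$ at $x$, and we add these to $Z$. The graph $Z$ stays connected, and its complementary regions lift to convex sets.

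On one new segment, select the points at distances $\ell,2\ell,\dots,\lfloor\rho/\ell\rfloor\ell$ from the old $Z$. All the points selected during the process form an $\ell$-separated set. Those outside the $\ell$-thin part are centers of disjoint embedded discs of radius $\ell/2$. So there are at most $Ce^{-\ell/2}n+o(n)$ selected points. Hence the process stops, and $Z$ has length at most $C\ell e^{-\ell/2}n+o(n)$.

Let $F_0$ be the union of the convex cores of those components of $X\setminus Z$ that have negative Euler characteristic. The length of $\partial F_0$ and the number $n-|\chi(F_0)|$ are at most twice the length of $Z$. The complement of $F_0$ is connected, and every point of $F_0$ is within $\ell$ of $\partial F_0$.

{\bf Step II.} The orthogeodesic arcs dual to the cut locus of $\partial F_0$ have length at most $2\ell$. After a subdivision with the same bound, they divide $F_0$ into at most $2n$ right-angled hexagons, each of area $\pi$. We will \emph{delete} some of these arcs, that is, cut along them.

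By the collar lemma in the double of $F_0$, the number of arcs shorter than $1$ is at most $C$ times the length of $\partial F_0$. Delete all three arcs of every hexagon that has such an arc, and discard that hexagon. The other hexagons have diameter bounded in terms of $\ell$. Their dual graph lifts to trees of valence at most $3$, which are quasi-isometric to the corresponding convex unions of hexagons, with constants depending on $\ell$. Map each vertex of such a tree to $\HH^3$ by applying $E$ to a point of its hexagon, chosen equivariantly.

{\bf Step III.} Fix $0<\nu\ll\delta/\ell$. A geodesic of length $j$ in one of the trees is \emph{bad} if the images of its endpoints are within $\nu j/4$. By Lemma \ref{epstein}, at most $C_\ell e^{\nu j/2}$ bad geodesics of length $j$ start at any vertex.

Delete each arc independently with probability $\nu$. A geodesic that projects to $j$ distinct edges survives with probability at most $e^{-\nu j}$. Choose $j_0$ with $2C_\ell\sum_{j\ge j_0}e^{-\nu j/2}<\nu$. Then for some outcome at most $C\nu n$ arcs are deleted, and at most $C\nu n$ orbits of such bad geodesics of length at least $j_0$ survive. Delete one arc from each of these.

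Finally, delete every arc that lies on a cycle of length at most $j_1$ in the dual graph, where $j_1$ is a large constant. The hexagons on such cycles lie in a thin part of $X$, so only $o(n)$ arcs are deleted.

Now no remaining geodesic of length between $j_0$ and $j_1$ is bad. By the local-to-global principle for quasi-geodesics \cite[Chapter 3]{CDP}, all remaining geodesics map to uniform quasi-geodesics once $j_1$ is large. The constants do not depend on $j_1$, so we may increase $j_1$ to obtain (4).

Let $F$ be the union of the convex cores of the remaining components of negative Euler characteristic. Each deleted arc adds at most $4\ell$ to the boundary length, lowers $|\chi|$ by at most $1$, and keeps the complement connected. So (1) holds by the choice of $\ell$ and $\nu$.
\end{proof}

\subsection{Marked surfaces}

\begin{definition}
A \emph{marked surface} is a compact oriented surface $F$, each component of which has boundary and is not a disc, with the following data.
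\begin{itemize}
\item Finitely many marked points on $\partial F$, at least one on each boundary curve. They have labels in $\ZZ/p\ZZ$, and the label increases by $1$ from each marked point $v$ to the next one $v^+$.
\item For each component, a homomorphism from its fundamental group to $\Gamma$, and an equivariant map $v\mapsto h_v\in\Phi$ on the marked points of its universal cover. These are taken up to translation by $\Gamma$.
\end{itemize}
It is \emph{$\kappa$-separated} if the following hold in the universal cover of each component.
\begin{enumerate}
\item $d(h_{v^+},h_vt)<\eta$ for all $v$.
\item $h_v(D_\kappa)\cap h_u(D_\kappa)=\emptyset$, unless $v$ and $u$ are within $100$ steps of each other on one boundary line.
\end{enumerate}
\end{definition}

\begin{lemma}\label{marking}
The surface $F$ of Proposition \ref{cut} has a $20$-separated marking with $V\le C\delta n$ marked points. Consecutive marked points are at distance at most $1$, and $d(h_vo,E(v))\le C$.
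\end{lemma}

\begin{proof}
For each boundary line of $\tilde F$, take the curve at distance $1$ from it, outside $\tilde F$. Since $\tilde F$ is convex, these curves are at least $2$ apart. Place equally spaced points $x_j$ on each curve, equivariantly, with a multiple of $p$ points per period and with spacing in $[\ell_0,2\ell_0]$. Here $\ell_0$ is a small constant, and the systole bound makes this possible. The marked points are the projections of the $x_j$ to $\partial\tilde F$.

Let $u_j\in\mathrm{PSL}_2(\mathbb R)$ send $i$ to $x_j$ and the horizontal direction to the direction of the curve. Let $\mu_j$ be the complex affine map sending $0,1$ to $i,u_j^{-1}(x_{j+1})$, and put $h^0_j=\mathsf m(u_j)\mu_j$. By compactness of the normalized maps, as $\ell_0\to0$ we have $(h_j^0)^{-1}h^0_{j+1}\to t$ uniformly. Also $h_j^0(D_{21})$ lies in the $f$-image of the disc about $x_j$ whose radius is $30$ times the spacing. Since $f$ is injective, condition (2) holds with radius $21$. Finally, replace each $h_j^0$ equivariantly by a nearby frame of $\Phi$.
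\end{proof}

\begin{lemma}\label{completion}
The conjugacy class of $G$ is determined by the marked surface $F$ and a \emph{completion}. This is a rooted labelled graph together with the identification of one marked point on each curve of $\partial F$ with a vertex of the graph. For a given $F$, the completion lies in a set of at most $e^{C\delta n}n^{n-n_F+2}$ possibilities.
\end{lemma}

\begin{proof}
Let $X_1$ have genus $g_1$ and $k$ boundary curves, so that $2g_1+k=n-n_F+2$. Its area and boundary length are at most $C\delta n$. So it has a triangulation with at most $C\delta n$ edges of length at most $C$, whose boundary vertices are the marked points. Cap its boundary curves with discs and take a tree--cotree decomposition.

The completion consists of the tree, the $2g_1$ remaining edges, and one marked point on each boundary curve. Working inwards from the leaves of the cotree, every other edge is a product of these edges and of boundary loops of $F$. So $F$ and the completion carry $\pi_1(X)$. By \eqref{graphs}, the graph can be chosen in $e^{C\delta n}n^{2g_1}$ ways, and the identifications in $e^{C\delta n}n^k$ ways.
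\end{proof}

\section{Regluing}\label{regluing}

In this section $\delta$ is fixed, and \emph{bounded} means bounded in terms of $\delta$ and the data of Section \ref{goodpants}. Let $F$ be marked as in Lemma \ref{marking}.

\subsection{A local rule for cells}

A \emph{chord} is a pair of marked points in one lift $\tilde F$. Two chords \emph{cross} if they are linked in the cyclic order of the marked points. Choose $T$ so that marked points within $2K+3$ of each other have frames within $T$, and call a chord \emph{short} if its frames are within $T$. By Proposition \ref{cut}, the graph of short chords has bounded valence and is uniformly quasi-isometric to $\tilde F$.

Choose $T'$ so that the four frames of two crossing short chords are within $T'$ of each other. A \emph{coloring} assigns one of $q$ colors to each marked point of $F$, so that marked points of one lift $\tilde F$ whose frames are within $T'$ have different colors. By Proposition \ref{cut} (4), we may assume that no marked point conflicts with itself. Each one conflicts with boundedly many others. So for a bounded $q$, there are at least $(q/2)^V$ colorings.

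Given a coloring, we build a set $\mathcal A$ of chords. Start with the chords $vv^+$, and go through the unordered pairs of colors in a fixed order. The short chords with the current pair of colors do not cross each other. The current $\mathcal A$ cuts them into segments, each lying in a complementary region $P$ of $\mathcal A$. Whenever an endpoint of a segment is interior to a side of $P$, slide it back to the initial vertex of that side, using the orientation of $\partial P$. Add the resulting nondegenerate chords to $\mathcal A$.

\begin{lemma}\label{cells}
The final $\mathcal A$ is an invariant set of non-crossing chords of bounded length. Whether a chord belongs to $\mathcal A$ is decided by the frames, colors and cyclic order in a bounded neighborhood of it. The set $\mathcal A$ cuts $F$ into polygons with boundedly many sides, and the dual tree of each $\tilde F$ is uniformly quasi-isometric to $\tilde F$.
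\end{lemma}

\begin{proof}
Sliding is weakly monotone on $\partial P$, so it creates no crossings. Each round at most doubles the maximal length and adds a bounded amount, and there are boundedly many rounds. This gives the bounds on length and range.

After its round, a short chord is homotopic to a path of bounded length in $\mathcal A$. So the graph $\mathcal A$ is connected and uniformly quasi-isometric to $\tilde F$. Connectedness implies that the complementary regions in $F$ are discs. The boundary of each lifted region is an isometrically embedded cycle in $\mathcal A$, since the chords do not cross. As $\mathcal A$ is uniformly hyperbolic, these cycles have bounded length. The last statement follows.
\end{proof}

We call these polygons \emph{cells}, and their interior sides \emph{arcs}. Fix a large bounded $r$. The \emph{type} of a cell is the isomorphism class of the union of the cells within distance $r$ of it in the dual tree. It records the boundary sides, the labels, the colors, and the frames up to $\Gamma$. The type of an arc is defined likewise, from the cells within distance $r-1$ of one of its two cells.

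There are boundedly many types. They have no symmetries, since $\Gamma$ is torsion-free and distinct marked points of $\tilde F$ have distinct frames. Let $F$ have $x_\alpha$ cells of type $\alpha$ and $y_\beta$ arcs of type $\beta$. Then $n_F=\sum y_\beta-\sum x_\alpha$.

A \emph{$d$-fold regluing} is obtained from $dx_\alpha$ numbered cells of each type $\alpha$ by gluing the two sides of each arc type by any bijection. The number of regluings, divided by the number of renumberings, is
$$W_d=\prod_\beta(dy_\beta)!\Big/\prod_\alpha(dx_\alpha)!.$$

\begin{lemma}\label{reglue}
If $r$ is large enough, every regluing $F'$ is a $10$-separated marked surface. The rule for $\mathcal A$, applied to $F'$ with its coloring, returns the cells from which $F'$ was glued.
\end{lemma}

\begin{proof}
Every ball of radius $r$ in a dual tree of $F'$ is a copy of a ball in a dual tree of $F$. By the local-to-global principle, the frames map geodesics of the dual tree, and also the boundary lines, to quasi-geodesics with constants independent of $r$. In particular, no component is a disc, and short chords have bounded length. The second statement now follows from the locality in Lemma \ref{cells}.

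It remains to check condition (2) of separation for marked points $v,u$ at distance more than $r/2$ in the dual tree. Let $\zeta(v,u)$ be the endpoint of the ray from $h_vo$ through $h_uo$. We use the following fact. If $h_v$ and $h_u$ are far apart, then a set that avoids a definite neighborhood of $\zeta(u,v)$, as seen from $h_uo$, is tiny and close to $\zeta(v,u)$, as seen from $h_vo$.

Take a marked point $u'$ near the geodesic from $v$ to $u$, at distance about $r/4$ from $v$. The discs $h_v(D_{20})$ and $h_{u'}(D_{20})$ are disjoint, as they are in $F$. By the fact, $\zeta(v,u')\notin h_v(D_{15})$. By stability of quasi-geodesics, $\zeta(v,u)\notin h_v(D_{12})$. In the same way, $\zeta(u,v)\notin h_u(D_{12})$. Applying the fact again, $h_u(D_{10})$ is a tiny disc near $\zeta(v,u)$, so it misses $h_v(D_{10})$.
\end{proof}

\subsection{Choosing the best pattern}

\begin{proposition}\label{best}
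For any small $\delta$, there are an integer $n$ and a colored marked surface $F$ as above such that, for all $d\ge1$,
$$W_d\ge\Big((q/2)^{V}A^n(dn)^{n_F}e^{-C\delta n}\Big)^d.$$
\end{proposition}

\begin{proof}
Take a large $n$ with $|\mathcal T_n|\ge(Ae^{-\delta}n)^n$. For each $G\in\mathcal T_n$, fix a marked surface $F$ and a completion, and consider all colorings of $F$.

The vector $(x_\alpha)$ determines $(y_\beta)$, $V$ and $n_F$. For a given vector, consider the pairs consisting of a gluing of numbered cells and a completion. Renumbering acts freely on these pairs, since a completion singles out a marked point in each component. Different choices of $G$ and of the coloring give different orbits. By Lemma \ref{completion},
$$|\mathcal T_n|\le\sum_{(x_\alpha)}(q/2)^{-V}\,W_1\,e^{C\delta n}n^{n-n_F+2},$$
where the sum is over the vectors that occur. It has polynomially many terms in $n$. So for large $n$, one vector satisfies $W_1\ge(q/2)^VA^nn^{n_F}e^{-C\delta n}$.

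We have $(dx)!\le d^{dx}x!^d$ and $(dy)!\ge d^{dy}y!^d(e(y+1))^{-d}$. Since there are boundedly many types, $W_d\ge(d^{n_F}W_1e^{-\delta n})^d$ for large $n$.
\end{proof}

\section{Geometric constructions}\label{constructions}

\subsection{Black and white pieces}

\begin{definition}
A \emph{piece} is a compact connected oriented surface with boundary, together with the following data:
\begin{itemize}
\item a homomorphism from its fundamental group to $\Gamma$, which is nontrivial on each boundary curve;
\item an equivariant choice of an open set $U_\lambda\subset S^2$ for each boundary line $\lambda$ of its universal cover, such that $U_\lambda$ and its complement both have nonempty interior.
\end{itemize}
It is \emph{black} if $U_\lambda\cap U_\mu=\emptyset$ whenever $\lambda\ne\mu$, and \emph{white} if $U_\lambda\cup U_\mu=S^2$ whenever $\lambda\neq\mu$. The \emph{gap} of a lift of a black piece is the interior of $S^2\setminus\bigcup_\lambda U_\lambda$.
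\end{definition}

Finite covers of a piece are unions of pieces of the same color. The next lemma is a version of the Klein--Maskit combination theorem.

\begin{lemma}\label{pingpong}
Let $S$ be a closed connected oriented surface with $\chi(S)<0$, glued from pieces. Suppose that each gluing curve joins a black piece to a white piece, with matching homomorphisms and sets. Suppose also that some gap is nonempty. Then:
\begin{enumerate}
\item distinct lifts of the gluing curves have distinct sets;
\item $\pi_1(S)\to\Gamma$ is injective, and its image $G$ is quasi-Fuchsian;
\item for each lift of a black piece, the limit set of $G$ misses the gap and meets every $U_\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Follow a geodesic in the tree dual to the lifted curves. When it crosses $\lambda$, define the \emph{forward set} to be $U_\lambda$ if it enters a white piece, and $S^2\setminus U_\lambda$ otherwise. By definition the forward sets decrease. They are alternately open and closed, so they decrease strictly. This proves (1). An element of the kernel therefore fixes every lifted curve, and so is trivial.

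The fixed points of the stabilizer of $\lambda$ lie in $\partial U_\lambda$, and all such points together are dense in the limit set. Starting from a black piece, the nesting puts them in the closure of the union of its sets. It also puts some of them in each of its sets. This proves (3). So the limit set is not all of $S^2$, and $G$ is quasi-Fuchsian by the theorem of Bonahon and Thurston \cite{Bon}.
\end{proof}

\begin{lemma}[Pants]\label{pants}
Every good pants is a black piece with nonempty gap, in such a way that each $U_\lambda$ contains a sector of half-width $1/10$.
\end{lemma}

\begin{proof}
The pants lies in $\Sigma$. Let $\psi$ be the quasiconformal map of Theorem \ref{goodsurface} (2), from the Fuchsian model. In the model, the boundary lines of the lifted pants cut off disjoint intervals of the circle. Over each interval, take the lens bounded by the two circular arcs that meet the interval at angle $\pi/4$ at its ends. These lenses are disjoint and miss the lifted pants. Let the $U_\lambda$ be their images under $\psi$.

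Normalize the interval to be the positive real axis, with $\psi$ fixing $0$ and $\infty$. At every scale $\psi$ is close to a linear map, since $w$ is small. So $U_\lambda$ contains every $z$ with $|z/y-1|<1/2$ for some $y\in\psi(\mathbb R_+)$. By Theorem \ref{goodsurface} (3), it contains a sector of half-width $1/10$.
\end{proof}

\begin{lemma}[Spacers]\label{spacer}
Let $c$ be good, and let $U\supset S_c(\theta,w)$ be a $c$-invariant open set whose complement has nonempty interior. Then there is a white piece of genus at least $3$ with two boundary curves, each mapping to $c$ with degree one and with opposite orientations. The \emph{near} one carries $U$, and the \emph{far} one carries $S_c(\theta+\pi,w)$.
\end{lemma}

\begin{proof}
Take $G_0\ni c$ as in Theorem \ref{goodsurface} (4). The open arcs $I^+,I^-$ of its limit set lie in $U^+=U$ and $U^-=S_c(\theta+\pi,w)$. By Scott's theorem \cite{Sco}, $\Sigma$ has finite covers of large genus in which $c$ lifts to a nonseparating simple closed curve with an arbitrarily wide collar. Cut along this curve. Give each boundary line the translate of $U^\pm$ that contains the arc on the side of the surface.

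Suppose that such pieces fail to be white for wider and wider collars. Then there are signs $i,j$ and elements $g_k\in G_0$ with $U^i\cup g_kU^j\ne S^2$, such that the axis of $c$ and its $g_k$-translate face each other on the sides $i$ and $j$, at distances tending to infinity. Multiply $g_k$ on both sides by powers of $c$ and pass to a subsequence. We may then assume that $g_ko$ converges to a point $x\in I^i$ and $g_k^{-1}o$ to a point $y\in I^j$. So $g_k\to x$ uniformly on the compact set $S^2\setminus U^j$, which misses $y$. Hence $g_k(S^2\setminus U^j)\subset U^i$ for large $k$, a contradiction.
\end{proof}

\subsection{Wheels}

The \emph{class} of a marked point $v$ consists of its label and the $\Gamma$-orbit of $(h_v,h_{v^+})$. Only finitely many classes $\tau$ occur in separated marked surfaces. The next lemma replaces an arbitrary boundary by covers of finitely many good curves.

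\begin{lemma}\label{wheel}
There are good curves $c_\tau$, and invariant open sets $U_\tau$ and $U_0$ that contain sectors of half-width $1/10$ for $c_\tau$ and $c_0$, with the following property. Let $F$ be a $10$-separated marked surface with $V$ marked points, and let $\sigma$ be a class-preserving permutation of the marked points. Then $F$ lies in a union $\hat F_\sigma$ of black pieces with $\chi(\hat F_\sigma)=\chi(F)-V$, whose boundary consists of:
\begin{enumerate}
\item for each $\tau$, a cover of $(c_\tau,U_\tau)$ whose fiber is the set of marked points of class $\tau$ and whose monodromy is $\sigma^{-1}$;
\item a cover of $(c_0,U_0)$ of degree $V/p$, whose components correspond to the cycles of $v\mapsto\sigma(v)^+$.
\end{enumerate}
At each lifted marked point $v$, the gap contains the $h_v$-image of the disc $\{|z-5i|<1\}$.
\end{lemma}

\begin{proof}
{\bf Step I.} We construct the surface. In a coordinate with $c_0(z)=e^{L_0}z$, put
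$$k_j(z)=e^{jL_0/p}\big(1+(e^{L_0/p}-1)z\big),\qquad j\in\ZZ.$$
Then $k_{j+p}=c_0k_j$, and $k_j^{-1}k_{j+1}$ is $O(\eta)$-close to $t$. The discs $k_j(D_{20})$ satisfy condition (2) of separation, and they miss $U_0=S_{c_0}(\pi,1)$.

For each $\Gamma$-orbit in $\Phi$ and each label $j$, apply Theorem \ref{connect} once. This gives, equivariantly for each $h$ in the orbit, a frame $h'$ near $h$ and a $\Gamma$-translate of the sequence $(k_i)$ whose $j$-th term is near $h'\iota$.

For each cycle of $v\mapsto\sigma(v)^+$, take an oriented annulus, and place the points of the cycle in order on one of its boundary curves. Join each marked point $v$ of $F$ to its copy by a band, called a \emph{rung}. Do this so that the result $\hat F_\sigma$ is oriented, and so that the segment $vv^+$ and the segment of the annulus leaving the copy of $v$ lie on the same boundary curve.

In the universal cover, let the lifted annulus at $v$ carry the translate of $(k_i)$ associated with $h_v$ and the label of $v$. This defines the homomorphism to $\Gamma$. The free boundaries of the annuli cover $c_0$. Every other boundary curve runs along $vv^+$, up the rung at $v^+$, back along an annulus, and down the rung at $\sigma^{-1}(v)$, and then repeats. In the coordinate $h'_v$, the holonomy of one such round is
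$$c_\tau=t_1\,\iota\,t_2^{-1}\,\iota^{-1},$$
where $t_1$ and $t_2$ are $O(\eta)$-close to $t$ and depend only on the class $\tau$ of $v$. Multiplying matrices gives $\operatorname{tr}c_\tau=\pm e^R(1+O(\eta))$. Since $\eta\ll\epsilon$, the curve $c_\tau$ is good.

{\bf Step II.} We define the sets. Put $\rho=e^{-R/2}$. The universal cover of a component of $\hat F_\sigma$ is a tree of \emph{blocks}, namely lifts of components of $F$ and of annuli, joined by rungs. Each rung has the frame $h'_v$ at one end and $h'_v\iota$ at the other. Call these the frames of the respective blocks.

For each frame $g$ of a block, remove the disc $g\{|z|<\rho\}$ from $S^2$, and call what remains the \emph{region} of the block. By separation, the removed discs have disjoint closures. The two discs of a rung are complementary, because $\iota$ exchanges the two sides of $\{|z|=\rho\}$. So the regions of different blocks are disjoint, except for the common circle of a rung.

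Let $Q=\{\rho\le|z|<2,\ |\arg z|<\pi/4\}$. For consecutive frames $g,g^+$ of a block, the set $g(Q)\cap g^+(-Q)$ is nearly a square with diagonal from $g(0)$ to $g^+(0)$, truncated at these two corners. These squares lie in the region of the block, and they are pairwise disjoint. For neighbors this holds since $Q\cap(-Q)=\emptyset$. Within $100$ steps it holds since the frames nearly differ by unit translations, and otherwise it holds by separation.

Give each boundary line over $c_\tau$ the union of the squares along it. Since $\iota$ preserves $|\arg z|$, consecutive squares meet in the same arc of a rung circle, so this union $U_\tau$ is open. Give the free boundary line of each lifted annulus its translate of $U_0$. All these sets are pairwise disjoint, and they miss the stated disc at $v$.

{\bf Step III.} We find a sector in $U_\tau$. In the coordinate $h'_v$, the fixed points $x^-$ and $x^+$ of $c_\tau$ are within $O(\rho^2)$ of $0$ and $t_1(0)$. Put $\zeta=(z-x^-)/(x^+-z)$. The part of the cone $|\arg\zeta|<1/4$ that lies between the two rung circles is contained in the square. The same holds in the next block, for a coordinate proportional to $\zeta$. The two cones agree up to an angle $O(\eta)$ along their common circle. These two blocks make up one period of $c_\tau$, over which a sector turns by $O(\epsilon)$. So $U_\tau$ contains a sector of half-width $1/10$.
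\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

By the definition of $A$, we have $\limsup s_2(g)^{1/2g}/g\le2A$. Since $s_1\le s_2$, it suffices to show that $\liminf s_1(g)^{1/2g}/g\ge2A$.

\subsection{Ports and junctions}

A \emph{port} $b$ is a pair $(c_b,U_b)$ of one of the following kinds: $(c_\tau,U_\tau)$, or $(c_0,U_0)$, or a specified cuff of a specified good pants with its set from Lemma \ref{pants}. There are finitely many ports. Choose one representative $c\in\Gamma$ for each unoriented good curve, and conjugate each port so that $c_b=c$ or $c_b=c^{-1}$. Call the port \emph{positive} or \emph{negative} accordingly.

For each port, choose $\theta_b$ with $S_c(\theta_b,w)\subset U_b$. We take $\theta_b\in\frac{2\pi}J\ZZ$ if $b$ is positive, and $\theta_b\in\frac{2\pi}J(\ZZ+\frac12)$ if $b$ is negative. There are more than $H$ choices. Lemma \ref{spacer} gives a spacer $W_b$, which we orient so that its near boundary is opposite to $c_b$. Its far set is $U'_b=S_c(\theta_b+\pi,w)$.

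Since $J$ is even and $w<1/J$, the far sets of a positive port $b$ and a negative port $b'$ on the same curve are disjoint. So an annulus with holonomy $c$ and sets $U_b',U'_{b'}$ is a black piece with nonempty gap. We call it the \emph{junction} $(b,b')$.

For one positive port $b_0$ of a good pants, we make the choice more carefully. At most $H$ limit sets of small subgroups contain the fixed points of its curve $c$. If such a limit set lies in the closure of the union of one positive and one negative far sector, it meets at most one positive far sector. So we can choose $\theta_{b_0}$ such that no limit set of this kind meets $U'_{b_0}$.

None of these choices depends on $\delta$.

\subsection{Closing up the regluings}

Fix a small $\delta$, and take $n$ and $F$ from Proposition \ref{best}. Let $m_\tau$ be the number of marked points of $F$ of class $\tau$, and let $m_0=V/p$. The cycle $\sum m_\tau c_\tau+m_0c_0$ is null-homologous in $M$, since it bounds $\hat F_{\mathrm{id}}$. By Theorem \ref{cobordism}, there are rational numbers $m_\Pi$, indexed by the oriented good pants, with
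\begin{equation}\label{balance}
\sum_\tau m_\tau c_\tau+m_0c_0+\sum_\Pi m_\Pi\,\partial\Pi=0,\qquad 0<m_\Pi\le CV.
\end{equation}
The upper bound holds because we can fix a linear right inverse of $\partial$ on the finite-dimensional space of null-homologous combinations. Positivity is arranged by adding multiples of the sums $\Pi+\bar\Pi$.

This gives each port a multiplicity $m_b\le C\delta n$, and we ignore ports of multiplicity zero. By \eqref{balance}, the positive and the negative ports on each curve have the same total multiplicity. So there are rational numbers $m_{bb'}>0$ for the junctions with
$$\sum_{b'}m_{bb'}=m_b,\qquad \sum_bm_{bb'}=m_{b'}.$$
Let $d$ be a large even integer for which all $dm_b$ and $dm_{bb'}$ are even integers. An \emph{assembly} is built by making the following choices.
\begin{enumerate}
\item A $d$-fold regluing $F'$, and an even permutation of its marked points of each class. By Lemmas \ref{reglue} and \ref{wheel}, these give $\hat F'_\sigma$.
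\item For each $\Pi$, a cover of degree $dm_\Pi$, given by two even permutations.
\item For each junction, a cover of degree $dm_{bb'}$, given by an even permutation.
\item For each port $b$, a connected cover of $W_b$ of degree $dm_b$. Its near boundary is identified with the cover of $c_b$ from (1) or (2), and its far boundary with the union of the junction covers that involve $b$.
\end{enumerate}

All the prescribed boundary monodromies in (4) are even. This is clear except over $c_0$. For $c_0$, the number of boundary curves of $F'$ is congruent to $\chi(F')=-dn_F$ modulo $2$, so $v\mapsto v^+$ is even. Hence $v\mapsto\sigma(v)^+$ has an even number of cycles, and the degree $dm_0$ is even too.

We count the choices in (4). Put $D=dm_b$, and let $\gamma\ge3$ be the genus of $W_b$. Choose any bijection between the near and far fibers. Then choose a transitive pair of permutations for the first handle; at least half of all pairs are transitive. Lemma \ref{frobenius} applies to the other $\gamma-1$ handles. This gives at least $\frac12D!^{2\gamma}=\frac12D!^{|\chi(W_b)|}$ choices.

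Every assembly is connected. Indeed, the covers in (4) are connected, and every black component meets one of them. Those over one curve are joined through junctions. Those over different curves are joined through pants, because $\Sigma$ is connected and contains all good pants. By Lemma \ref{pingpong}, every assembly gives a surface subgroup of size
$$N=d\Big(n_F+V+\sum_\Pi m_\Pi+\sum_bm_b|\chi(W_b)|\Big),\qquad |N-dn|\le C\delta dn.$$

Divide the number of choices by the number of renumberings of the cells and of the sheets in (2) and (3). The number of isomorphism classes of assemblies is then at least
$$C^{-1}\,W_d\prod_\tau(dm_\tau)!\prod_\Pi(dm_\Pi)!\prod_b(dm_b)!^{|\chi(W_b)|}.$$
For $m\le C\delta n$, we have $(dm)!\ge(dm/e)^{dm}\ge(dn)^{dm}e^{-\xi(\delta)dn}$. There are at most $C$ such factors. By Proposition \ref{best}, the number of isomorphism classes is at least
\begin{equation}\label{assemblies}
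(q/2)^{dV}A^{dn}(dn)^Ne^{-\xi(\delta)dn}.
\end{equation}

\subsection{Recovering an assembly from its group}

\begin{lemma}\label{multiplicity}
Each conjugacy class of surface subgroups comes from at most $q^{dV}e^{\xi(\delta)dn}$ isomorphism classes of assemblies.
\end{lemma}

\begin{proof}
Each boundary curve of a black piece covers a fixed based curve, belonging to a port or to one side of a junction. A \emph{sheet} is a preimage of the base point, and its \emph{name} is that port or side. The sheets over $c_\tau$ are the marked points of class $\tau$, and for these we add the class of $v^+$ to the name. There are at most $C$ names and at most $C\delta dn$ sheets.

A lifted sheet has a \emph{position} $\gamma\in\Gamma$. The set of its line is the $\gamma$-translate of the set of its name, and the next sheet on the line has position $\gamma c$, where $c$ is the curve of its name. By Lemma \ref{pingpong} (1), a lifted sheet is determined by its position and this set.

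{\bf Step I.} Given the group $G$, we count the possible lists of named positions in $G\backslash\Gamma$. Let $\gamma$ be a position. The limit set of $G$ contains the fixed points of $\gamma c\gamma^{-1}$. By Lemma \ref{pingpong} (3), it misses the $\gamma$-translate of one of at most $C$ fixed round discs. For wheels this disc is given by Lemma \ref{wheel}, and for pants and junctions we take a disc in the gap.

So $\gamma o$ is within $C$ of the boundary of the convex hull of the limit set. Modulo $G$, this boundary has area at most $4\pi N$ and systole at least that of $M$. Hence only $CN$ cosets can be positions. The list is a subset of size at most $C\delta dn$ of a set of size at most $Cdn$, so there are at most $e^{\xi(\delta)dn}$ possible lists.

{\bf Step II.} We recover the assembly from the list. Consider the permutations $v\mapsto v^+$ and $\sigma$, and all the monodromies and identifications in (2), (3) and (4). Each sends a lifted sheet at position $\gamma$ to one at position $\gamma g$, where $g$ and the set of the new sheet are known from the name. So the list determines all of them.

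In particular, the list gives the sequence of frames along each boundary line of $F'$, and its stabilizer in $G$. So it determines the curves $\partial F'$ and all the gluing curves in the closed surface with group $G$. The subsurface $F'$ is the part bounded by $\partial F'$ that contains no gluing curve. After choosing one of the two orientations, we have recovered $F'$ as a marked surface. It has at most $q^{dV}$ colorings, and each determines the cells by Lemma \ref{reglue}.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{main}]
We have $V\le C\delta n$, so \eqref{assemblies} and Lemma \ref{multiplicity} show that the assemblies give at least
\begin{equation}\label{lower}
\big(Ae^{-\xi(\delta)}N\big)^N
\end{equation}
conjugacy classes of size $N$.

For such a group $G$, let $G^+<\Gamma$ be the stabilizer of a component of its domain of discontinuity. It is a surface subgroup that contains $G$ with finite index, and it depends only on the commensurability class of $G$. At a lift of a junction $(b_0,b')$, the limit set of $G$ contains the fixed points of $c$, lies in the closure of $U'_{b_0}\cup U'_{b'}$, and meets $U'_{b_0}$. By the choice of $\theta_{b_0}$, the group $G^+$ is not small.

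So if $G\ne G^+$, the size $n'$ of $G^+$ divides $N$ and satisfies $n_0\le n'\le N/2$. By Lemma \ref{frobenius}, the number of such classes $G$ is at most
$$\sum_{n'}(A_1n')^{n'}\,CN\,(N/n')^N\le CN^2(A_1/n_0)^{N/2}N^N\le CN^2(AN/4)^N.$$
For small $\delta$ and large $N$, this is less than half of \eqref{lower}. The other classes satisfy $G=G^+$, so they are pairwise incommensurable.

With $\delta$ and $n$ fixed, the admissible sizes $N$ include all large terms of an arithmetic progression. Given a large $g$, take such an $N$ with $2g-O(1)\le N\le2g-2$. Then
$$\liminf_{g\to\infty}\frac{s_1(g)^{1/2g}}g\ge2Ae^{-\xi(\delta)}.$$
Letting $\delta\to0$ proves the theorem, with $\mathsf c(M)=2A$.
\end{proof}

\end{document}
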